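\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Disc embedding for $\pi_1$-null configurations]{Disc embedding holds for $\pi_1$-null hyperbolic pairs and for $\pi_1$-null capped surfaces with dual spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a $4$-manifold with arbitrary fundamental group, algebraically hyperbolic pairs of immersed spheres with $\pi_1$-null union are homotopic to locally flat embedded pairs. Freedman and Quinn proved this up to $s$-cobordism; we remove the $s$-cobordism. The same argument replaces a $\pi_1$-null capped surface whose body has a dual sphere by a locally flat disc. Thus, in the presence of a dual sphere, Casson towers of height three suffice for disc embedding.
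\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a smooth, connected, oriented $4$-manifold, possibly with boundary. A subset $X\subset M$ is \emph{$\pi_1$-null} if every loop in $X$ is null-homotopic in $M$. It is \emph{$\pi_1$-negligible} if $\pi_1(M\setminus X)\to\pi_1(M)$ is an isomorphism. For a union of surfaces, the latter means that each surface has a \emph{dual sphere}: an immersed sphere that meets the union in a single transverse point, lying on that surface. All surfaces are compact and oriented, and all immersions are generic.

Freedman's disc embedding theorem turns algebraic intersection data into locally flat embeddings when $\pi_1(M)$ is a good group~\cite{Freedman},~\cite[5.1A]{FQ}. According to a recent preprint~\cite{OpenAI}, no group containing a free group of rank two is good. The main positive result for arbitrary groups concerns $\pi_1$-null collections of spheres. It is due to Freedman and Quinn~\cite[Chapter~6]{FQ}, and it finds the embeddings in some manifold $s$-cobordant to $M$. We find them in $M$ itself.

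\begin{thm}\label{thm:pairs}
Let $f_1,g_1,\dots,f_n,g_n$ be immersed spheres in $M$ whose union is $\pi_1$-null and whose integer homological intersection numbers are
\[f_i\cdot g_j=\delta_{ij},\qquad f_i\cdot f_j=g_i\cdot g_j=0\qquad\text{for all }i,j.\]
Then these spheres are homotopic to locally flat embedded spheres that are disjoint, except that the two spheres of each pair meet transversely in one point. In particular, $M$ is homeomorphic to $M'\#\,n(S^2\times S^2)$ for some topological manifold $M'$.
\end{thm}

There is a companion result for discs. An immersed surface attached to an embedded surface $\Sigma$ along a curve $\gamma$ is \emph{framed} if the normal field of $\gamma$ in $\Sigma$ extends to a nowhere zero normal field on it. A \emph{cap} is a framed immersed disc attached to $\Sigma$ whose interior misses $\Sigma$. A \emph{capped surface} consists of a properly embedded surface $\Sigma$, its \emph{body}, with one boundary circle on each component, together with caps on all curves of a geometric symplectic basis $\alpha_i,\beta_i$ of $\Sigma$. The caps may intersect each other arbitrarily.

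\begin{thm}\label{thm:capped}
Suppose that a capped surface in $M$ is $\pi_1$-null and that its body $\Sigma$ is $\pi_1$-negligible. Then $\partial\Sigma$ bounds disjoint locally flat discs in $M$, which induce the same framing on $\partial\Sigma$ as $\Sigma$ does.
\end{thm}

No assumption is made on the framings, intersections or fundamental groups of the dual spheres of $\Sigma$. Applications to Casson towers of heights two and three are given in Section~\ref{sec:app}.

The only non-smooth embedding theorem we use is the following form of Freedman's theorem, due to Cha and Powell~\cite[Theorem~A]{CP}.
\begin{equation}\tag{$*$}\label{eq:CP}
\parbox{0.85\textwidth}{\emph{Every Casson tower of height four contains a locally flat embedded disc whose framed boundary is the framed attaching circle.}}
\end{equation}
The rest is a smooth construction, carried out in Section~\ref{sec:proof}. To state it, call an embedded surface $F$ \emph{towered} if it has a geometric symplectic basis $a_j,b_j$ such that the curves $b_j$, framed by $F$, bound disjoint Casson towers of height four that otherwise miss $F$.

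\begin{prop}\label{prop:main}
\begin{enumerate}[\rm(i)]
\item In the situation of Theorem~\ref{thm:pairs}, there are disjoint embedded closed connected surfaces $F_i$, and immersed spheres $g_i'$ homotopic to $g_i$, all with trivial normal bundles and with $\pi_1$-null union, such that:
\begin{itemize}
\item $F_i\cap g_j'$ consists of $\delta_{ij}$ transverse points;
\item $F_i$ and $f_i$ have homologous lifts to the universal cover of $M$;
\item $F=\bigcup F_i$ is towered in the complement of the $g_j'$.
\end{itemize}
\item In the situation of Theorem~\ref{thm:capped}, the curves $\alpha_i$ bound disjoint embedded connected framed surfaces $F_i$ with interiors in $M\setminus\Sigma$, such that $F=\bigcup F_i$ is towered in the complement of $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:pairs} and~\ref{thm:capped}]
By~\eqref{eq:CP}, the curves $b_j\subset F$ bound disjoint framed locally flat discs inside the towers. Surger $F$ along these discs.

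In case~(ii), this turns the $F_i$ into disjoint locally flat framed discs bounded by the $\alpha_i$, with interiors disjoint from $\Sigma$. Surgery on $\Sigma$ along them produces disjoint locally flat discs bounded by $\partial\Sigma$. Each is homologous rel boundary to the corresponding component of $\Sigma$, so it induces the same framing. This proves Theorem~\ref{thm:capped}.

In case~(i), we obtain disjoint locally flat spheres $f_i'$ with trivial normal bundles, such that $f_i'\cap g_j'$ consists of $\delta_{ij}$ points. Surgery does not change the homology class of a lift to the universal cover. Hence $f_i'$ is homotopic to $f_i$ by the Hurewicz theorem.

It remains to embed the $g_j'$. At each double point of $g_i'\cap g_j'$ with $i\leq j$, tube a sheet of $g_j'$, along an arc in $g_i'$, into a new parallel copy of $f_i'$. With disjoint arcs, the resulting spheres are disjoint, embedded, and still geometrically dual to the $f_i'$. Since $\bigcup g_j'$ is $\pi_1$-null, it lifts homeomorphically to the universal cover. There, each tube changes the class of $g_j'$ by plus or minus one fixed lift of $f_i'$, according to the sign of the double point. For fixed $i$ and $j$ these signs add up to zero, because $g_i\cdot g_j=0$ and the normal bundles are trivial. So the homotopy classes are unchanged. Finally, each embedded pair has a neighborhood homeomorphic to a punctured $S^2\times S^2$.
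\end{proof}

We end the introduction with earlier work. For the version of Theorem~\ref{thm:pairs} up to $s$-cobordism, see also Krushkal and Quinn~\cite{KQ}. That version suffices to solve surgery problems, and $\pi_1$-null kernels are used in this way to slice links in~\cite{FT2,CKP}. It does not identify the manifold containing the embeddings, since the $s$-cobordism theorem is not available for general groups. To our knowledge, it was not known whether the $s$-cobordism can be removed.

The height in~\eqref{eq:CP} was six in~\cite{Freedman} and five in~\cite{GS}. Cha and Powell~\cite{CP} also treat towers of height three, and capped gropes of height at least $1.5$, when a certain image of their fundamental group is good. They treat a tower of height two when its second stage lies in a simply connected submanifold missing the first stage. They do not need dual spheres; we need neither good groups nor simply connected submanifolds. We do \emph{not} decide whether every Casson tower of height three contains a locally flat disc without a dual sphere; see Remark~\ref{rem:limit}.

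Our construction follows Casson's~\cite{Casson}, and obtains disjoint dual spheres by the contraction technique of~\cite[2.3]{FQ}. The use of finger moves to reach Milnor's nilpotent link groups~\cite{Milnor} is an idea we take from Freedman and Teichner~\cite{FT1,FT2}.

\section{Applications}\label{sec:app}
Representing homology classes by immersed spheres gives the following form of Theorem~\ref{thm:pairs}.

\begin{corollary}\label{cor:split}
Let $N\subset M$ be a connected codimension zero submanifold for which $\pi_1(N)\to\pi_1(M)$ is trivial. If the intersection form on the image of $\pi_2(N)\to H_2(N;\mathbb Z)$ contains an orthogonal sum of $n$ hyperbolic planes, then $M$ is homeomorphic to $M'\#\,n(S^2\times S^2)$ for some topological manifold $M'$.\qed
\end{corollary}

Section~\ref{sec:example} contains examples with free fundamental group. Next, we apply Theorem~\ref{thm:capped}.

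\begin{corollary}\label{cor:casson}
Let $T$ be a disjoint union of finitely many Casson towers in $M$, meeting $\partial M$ in their attaching regions. Assume that the union of the first stage discs is $\pi_1$-negligible, and that one of the following holds:
\begin{enumerate}[\rm(a)]
\item the towers have height two and $T$ is $\pi_1$-null;
\item the towers have height three.
\end{enumerate}
Then the framed attaching circles bound disjoint locally flat discs in $M$.
\end{corollary}

\begin{proof}
The first two stages of a tower of height three are $\pi_1$-null in the tower, so it suffices to treat~(a).

We use Ray's observation~\cite[Proposition~3.1 and its proof]{Ray}; see also~\cite[Section~3]{CP}. The framed attaching circle of a kinky handle bounds an embedded surface in the handle, and the curves of a symplectic basis of this surface are joined by disjoint framed annuli to parallel copies of the tip circles. In the first stages of $T$, this gives a surface $\Sigma$. The parallel tip circles bound immersed discs in the second stages, which become framed after adding local kinks. We obtain a capped surface inside $T$, so it is $\pi_1$-null.

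A meridian of an attaching circle is a meridian both of a first stage disc and of $\Sigma$. It is null-homotopic in the complement of the first stage discs, hence in the complement of the interiors of the first stage kinky handles, hence in $M\setminus\Sigma$. Thus Theorem~\ref{thm:capped} applies.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:proof}
We begin with an outline. When $\pi_1(M)\neq1$, Casson's construction stops because the double point loops of a newly chosen disc need not be null-homotopic. We therefore remove \emph{all} double points of each new disc, by tubing into dual spheres. If these spheres are pairwise disjoint and each is $\pi_1$-null, then the resulting disc is $\pi_1$-null, whatever the original double point loops were. The spheres are produced, one at a time, near a $\pi_1$-null $2$-complex $P$. For this the new discs have to miss $P$, so $P$ must also be $\pi_1$-negligible. A nilpotence argument arranges both properties at once.

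We recall some standard operations; see~\cite[Chapters~1 and~2]{FQ}. An immersed sphere is called \emph{framed} if its normal bundle is trivial. A sphere of square zero can be made framed by adding local kinks, and its double points then have signed count zero.

\smallskip
\noindent\emph{Tubing.} Suppose that sheets $S$ and $S'$ meet at $x$, and that a closed surface $s$ meets $S'$ at $p$. To tube $S$ into $s$, delete small discs about $x\in S$ and $p\in s$, and insert the normal circle bundle of $S'$ over an arc from $x$ to $p$.

\smallskip
\noindent\emph{Rim tori.} The rim torus over a curve $\gamma$ in an embedded surface is a thin normal circle bundle of the surface over $\gamma$. It bounds a solid torus. If another surface is attached along a curve transverse to $\gamma$, the rim torus meets it once for each intersection point of the two curves. Surfaces attached along crossing curves are always taken to leave the crossing point in different normal directions.

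\smallskip
\noindent\emph{Finger moves.} Let $m$ be a meridian of a sheet of a $2$-complex $P$, and let $w\in\pi_1(M\setminus P)$. Pushing a finger of the sheet along $w$ and through the sheet itself adds the relation $[m,wmw^{-1}]=1$ to $\pi_1(M\setminus P)$~\cite{Casson}.

\smallskip
\noindent\emph{Contraction.} Let $T$ be an embedded torus with two caps on dual curves. Symmetric surgery gives an immersed sphere near $T$ and its caps, homologous to $T$ and equal to $T$ away from the caps. Surfaces that miss $T$ but meet the caps can be pushed off this sphere by a regular homotopy supported near the caps. This creates new intersections only among the pushed surfaces~\cite[2.3]{FQ}.

\smallskip
\noindent\emph{Boundary twists.} Twisting a disc about the surface to which it is attached changes its relative Euler number by $\pm1$ and creates one intersection with that surface.

\smallskip
We also fix conventions for Casson towers. For an immersed disc $E$ with framed boundary, let $E\cdot E$ be the relative normal Euler number plus twice the signed count of double points. A regular neighborhood of $E$ is a \emph{kinky handle} with \emph{core} $E$, and its attaching framing is the one for which $E\cdot E=0$. An identification with the standard model provides a framed \emph{tip circle} for each double point. Each tip circle is joined by a radial annulus to a double point loop, and these loops are the images of disjoint arcs. A Casson tower is built by repeatedly attaching kinky handles to all tip circles.

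\begin{definition}\label{def:config}
Consider disjoint embedded connected surfaces $F_i$, a geometric symplectic basis $a_j,b_j$ of $F=\bigcup F_i$, and caps $A_j$ on the curves $a_j$ only. A \emph{configuration} $P$ is a $\pi_1$-null union of these with one of the following.
\begin{enumerate}[(I)]
\item Framed immersed spheres $g_i$ of square zero, such that $F_i\cap g_k$ consists of $\delta_{ik}$ points, away from the basis curves. Here the $F_i$ are closed with trivial normal bundles, and we set $\Sigma=\emptyset$.
\item The $\pi_1$-negligible surface $\Sigma$ of Theorem~\ref{thm:capped} and caps $D_i$ on the curves $\beta_i$. Here $F_i$ is a framed surface attached along $\alpha_i$ with interior disjoint from $\Sigma$, and the interiors of all caps miss $\Sigma\cup F$.
\end{enumerate}
The caps, and in type~(I) the spheres $g_i$, are the \emph{free sheets} of $P$. Free sheets may intersect each other and themselves.
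\end{definition}

Every neighborhood of a configuration contains framed spheres $\tau_i$ of square zero such that $\tau_i$ meets $\Sigma\cup F$ in exactly one point, which lies on $F_i$. In type~(I), take a parallel copy of $g_i$. In type~(II), take the rim torus of $\Sigma$ over a curve parallel to $\beta_i$, and surger it using two parallel copies of $D_i$.

\begin{lemma}\label{lem:exist}
In the situation of Theorem~\ref{thm:pairs}, after adding local kinks to the $g_i$, there is a configuration of type~{\rm(I)} in which $F_i$ and $f_i$ have homologous lifts to the universal cover. In the situation of Theorem~\ref{thm:capped}, there is a configuration of type~{\rm(II)}.
\end{lemma}

\begin{proof}
Join the components of the given $2$-complex by arcs in a tree-like way. We work in a regular neighborhood $N$ of the result, which is connected and $\pi_1$-null.

For type~(I), make all spheres framed by adding local kinks. Set aside one positive point of each $f_i\cap g_i$. The remaining double points involving some $f_i$ can be arranged in pairs of opposite sign, the two points of a pair lying on the same spheres. For each pair, join the two points by an arc in one of the spheres involved, choosing $g_k$ if one of them is some $g_k$. Take these arcs disjoint from each other and from all other double points. Delete small discs from the two sheets transverse to each arc, and insert the normal circle bundle over the arc.

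This turns the $f_i$ into disjoint embedded oriented surfaces $F_i$, homologous to $f_i$ in $N$, with $F_i\cap g_k$ consisting of $\delta_{ik}$ points. Let the $a_j$ be the meridians of the tubes, and complete them to a geometric symplectic basis. Each $a_j$ bounds a framed meridian disc. If the interior of this disc meets $F_i$, it does so once, and we remove the intersection by tubing into a parallel copy of $\tau_i$. This yields the caps $A_j$.

For type~(II), let $C_i$ and $D_i$ be the given caps on $\alpha_i$ and $\beta_i$. Define $\tau_i$ as above, and define $\tau_i'$ in the same way from $\alpha_i$ and $C_i$. These framed spheres are homologous to rim tori in $N\setminus\Sigma$. So their algebraic intersections with each other vanish and, for suitable orientations,
\[\tau_i\cdot C_k=\tau_i'\cdot D_k=\delta_{ik},\qquad \tau_i\cdot D_k=\tau_i'\cdot C_k=0.\]
By taking connected sums of the $C_i$ with copies of these spheres inside $N\setminus\Sigma$, we arrange that the signed counts of interior double points of $C_i\cap D_k$ and $C_i\cap C_k$ vanish for all $i$ and $k$. The $C_i$ remain caps. Now add tubes as before, with $C_i$ in place of $f_i$ and $D_k$ in place of $g_k$, and with no point set aside. This gives disjoint embedded framed surfaces $F_i$ whose interiors miss $\Sigma$ and the $D_k$. The caps $A_j$ are obtained as before.
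\end{proof}

\begin{lemma}\label{lem:negligible}
A configuration $P$ can be turned into a $\pi_1$-negligible configuration by finitely many finger moves of its free sheets. Afterwards, for each $i$ there is an immersed sphere $d_i$ of even square that meets $P$ in exactly one point, which lies on $F_i$.
\end{lemma}

\begin{proof}
Let $N$ be a component of a regular neighborhood of $P$, and set
\[\Lambda=\pi_1(N\setminus P),\qquad K=\ker\bigl(\Lambda\to\pi_1(N\setminus\Sigma)\bigr).\]
The subgroup $K$ is normally generated by meridians of $F$ and of the free sheets. The sphere $\tau_i$ expresses a meridian of $F_i$ as a product of conjugates of meridians of free sheets and their inverses. So the meridians of the free sheets normally generate~$K$.

For each free sheet $\sigma\subset N$ there is a closed connected surface $R_\sigma\subset N$ with the following properties. It has square zero, it meets $P$ in a single point, which lies on $\sigma$, and one curve from each pair of a symplectic basis of $R_\sigma$ is null-homotopic in $N\setminus\Sigma$. Indeed:
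\begin{itemize}
\item For $\sigma=A_j$, take the rim torus of $F$ over $b_j$. Its fiber circle bounds a meridian disc of $F$.
\item For $\sigma=g_i$, take a push-off of $F_i$ that, along each $a_j$, is pushed away from $A_j$. This exists because the normal bundle is trivial and the $a_j$ are part of a basis of $H_1(F)$. The curves $a_j$ are null-homotopic in $N$.
\item For $\sigma=D_i$, take the rim torus of $\Sigma$ over a curve parallel to $\alpha_i$. One of its longitudes is homotopic in $N\setminus\Sigma$ to a boundary-parallel curve of $F_i$. This curve contracts in the union of the interior of $F_i$ with the caps $A_j$.
\end{itemize}
Puncturing $R_\sigma$ shows that the meridian of $\sigma$ lies in $[K,\Lambda]$. Hence
\begin{equation}\label{eq:K}
K=[K,\Lambda],
\end{equation}
and $K$ dies in every nilpotent quotient of $\Lambda$.

Next, let $\Gamma$ be the kernel of $\pi_1(M\setminus P)\to\pi_1(M)$, and let $\mathcal X$ be the set of all conjugates in $\pi_1(M\setminus P)$ of meridians of free sheets. Since $\Sigma$ is $\pi_1$-negligible, $\Gamma$ is also the kernel of the map to $\pi_1(M\setminus\Sigma)$. As above, it follows that $\mathcal X$ generates $\Gamma$. Let $R$ be the normal subgroup of $\pi_1(M\setminus P)$ generated by
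\[[x,wxw^{-1}],\qquad x\in\mathcal X,\ w\in\Gamma.\]
In the group $\Gamma/R$, the normal closure of each $x\in\mathcal X$ is abelian. A product of finitely many abelian normal subgroups is nilpotent, by Fitting's theorem. Therefore every finitely generated subgroup of $\Gamma/R$ is nilpotent.

Since $P$ is $\pi_1$-null, the finitely generated group $\Lambda$ maps into $\Gamma$. Its image in $\Gamma/R$ is nilpotent, so $K$ maps into $R$ by~\eqref{eq:K}. This holds for every component $N$. Consequently, finitely many relations
\[[m,wmw^{-1}]=1,\qquad m\text{ a meridian of a free sheet},\ w\in\Gamma,\]
kill the meridians of all free sheets, and hence kill $\Gamma$. Perform the corresponding finger moves. The resulting complex is $\pi_1$-negligible. It is still $\pi_1$-null, because every guiding loop $w$ is null-homotopic in $M$. The other conditions of Definition~\ref{def:config} are unaffected.

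Finally, construct $\tau_i$ and the $R_\sigma$ for the new configuration. Remove each intersection of $\tau_i$ with a free sheet $\sigma$ by tubing into a parallel copy of $R_\sigma$. The resulting immersed surface meets $P$ only in one point of $F_i$. Its square is even, since its class is a sum of classes of square zero. It lies in a $\pi_1$-null neighborhood of $P$, so its curves that avoid the intersection point are null-homotopic in $M\setminus P$. Surgery along such null-homotopies, followed by a generic perturbation, gives $d_i$.
\end{proof}

By general position, the finger moves in Lemma~\ref{lem:negligible} can be chosen to miss any further given $2$-complex that meets the free sheets only in their boundaries.

To describe the intermediate steps of the construction, we use the following term. A \emph{system} $Z$ of height $k\geq1$ on $P$ consists of immersed discs, arranged in $k$ stages, whose interiors miss $P$. The first stage is attached to $F$ along the curves $b_j$. The first $k-1$ stages are the cores of disjoint Casson towers, framed by $F$. If $k>1$, the discs of stage $k$ are attached to the double point loops of stage $k-1$, and begin with the radial annuli to the tip circles. The discs of stage $k$ may intersect all discs of $Z$ transversely, and nothing is required of their framings.

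\begin{lemma}\label{lem:duals}
Let $Z$ be a system on a configuration $P$, and let $E_1,\dots,E_r$ be discs of $Z$, with repetitions allowed. After a regular homotopy of the free sheets away from $Z$, which again yields a configuration, there are pairwise disjoint framed immersed spheres $s_1,\dots,s_r$ in $M\setminus P$ with the following properties. Each $s_l$ is $\pi_1$-null, has square zero, and meets $Z$ in exactly one point, which lies on $E_l$.
\end{lemma}

\begin{proof}
We construct the spheres one at a time. Let $Y$ be the union of those already constructed. It is compact, misses $P$, and meets $Z$ in finitely many points. We find a sphere $s$ for a given disc $E$ by induction on the stage of $E$, keeping $s$ and all modifications of $P$ away from $Y$.

Suppose first that $E$ is attached along $b_j\subset F_i$. Choose a regular neighborhood $N$ of $P$ that misses $Y$. Let $a\subset F_i$ be a curve parallel to $a_j$, and let $T\subset N$ be the rim torus over $a$. Then $T$ misses $P$ and meets $Z$ in one point, on $E$.

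The torus $T$ has two caps in $N$. A parallel copy of $A_j$, shortened so as to begin on $T$, caps a longitude. For the other cap, choose an arc in $F_i$ from $a$ to the point $F_i\cap\tau_i$ that avoids all curves $b_l$ and does not meet $a$ again. The normal circle bundle over this arc, together with the punctured sphere $\tau_i$, caps a fiber circle of $T$. Both caps are framed, because $A_j$ and $\tau_i$ are.

Since $Z$ meets $P$ only along the curves $b_l$, these two caps miss $Z$ if they are taken close enough to $P$. They also miss $\Sigma\cup F$. Thus they meet $P\cup Z\cup Y$ only in finitely many points of the free sheets. Contract $T$ to a sphere $s$, and push the free sheets off $s$. All of this takes place in $N$, so $s$ and the modified $P$ are $\pi_1$-null. The only new intersections in $P$ are between free sheets, so $P$ is still a configuration. The sphere $s$ misses $P\cup Y$ and meets $Z$ only in the point $T\cap E$.

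Now suppose that $E$ is attached to the loop of a double point $q$ of a disc $E^-$ of the previous stage. By induction, there is a sphere $s^-$ for $E^-$. A small Clifford torus at $q$, that is, a product of meridians of the two sheets through $q$, misses $P\cup Y$ and meets $Z$ once, on $E$. One of its two circle factors bounds an immersed disc made of the punctured sphere $s^-$ and a thin tube along an arc in $E^-$. We choose this arc to avoid the double point loops of $E^-$ and all its other intersection points with $Z\cup Y$. This is possible because disjoint arcs in the interior of a disc do not disconnect it.

Surger the Clifford torus along two parallel copies of this disc. The resulting sphere $s$ misses $P\cup Y$ and meets $Z$ once, on $E$. It lies in a regular neighborhood of $s^-$ with an arc attached at one end, so it is $\pi_1$-null.

In both cases $s$ is homologous to a null-homologous torus. So it has square zero, and we may take it to be framed.
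\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Start with a configuration from Lemma~\ref{lem:exist}. We prove the following statement by induction on $k$. After a regular homotopy of the free sheets that yields a configuration $P$, the curves $b_j$, framed by $F$, bound disjoint Casson towers of height $k$ that otherwise miss $P$ and whose top stage discs are $\pi_1$-null. The case $k=4$ is the proposition. Let $k\geq1$, and assume the statement for $k-1$ if $k>1$.

\smallskip
\noindent\emph{Step 1: choosing discs.}
Apply Lemma~\ref{lem:negligible}, with finger moves that miss the stages already constructed. The curves to be capped are push-offs of the $b_j$ if $k=1$, and the tip circles of stage $k-1$ otherwise. They are null-homotopic in $M$, because $P$ and the discs of stage $k-1$ are $\pi_1$-null. Hence they are null-homotopic in $M\setminus P$. Generic null-homotopies complete the towers to a system $Z$ of height $k$.

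\smallskip
\noindent\emph{Step 2: parity.}
We arrange that $E\cdot E$ is even for every disc $E$ of stage $k$. Suppose that it is odd.

If $k=1$ and $E$ is attached to $F_i$, apply a boundary twist. Remove the new intersection with $F_i$ by tubing into a copy of $d_i$, along an arc that avoids the basis curves. Since $d_i$ has even square, the parity has changed, and the interior of $E$ again misses $P$.

If $k>1$, let $q$ be the double point to which $E$ belongs. We change the identification of the kinky handle containing $q$ with its standard model, as in~\cite{Casson}. Take a small annulus in the core around one of the two preimages of $q$. Rotate the normal discs over this annulus through an angle that increases from $0$ to $2\pi$ across it. This defines a self-diffeomorphism of the kinky handle that fixes the core, the attaching region and the other tip circles. The double point loop of $q$ crosses the annulus once, so the derivative of the diffeomorphism along that loop represents the generator of $\pi_1(SO(4))$. Reattach $E$ to the new framed tip circle by a homotopy near the double point loop. Its relative second Stiefel--Whitney number, which is $E\cdot E$ modulo $2$, has now changed. This may create intersections with discs of $Z$, which are allowed in a system.

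\smallskip
\noindent\emph{Step 3: removing intersections.}
Consider all double points of $Z$ that involve a disc of stage $k$. At each such point $x$, choose a sheet belonging to stage $k$, and let $E_x$ be the disc containing the other sheet. Lemma~\ref{lem:duals} provides pairwise disjoint spheres $s_x$, with $s_x$ dual to $E_x$. The lemma does not alter $Z$, so the list of points $x$ does not change. Tube the chosen sheet at $x$ into $s_x$. We use disjoint arcs in the discs $E_x$ that avoid the double point loops of the lower stages and all other intersection points.

Now the discs of stage $k$ are pairwise disjoint, and their interiors miss $P$ and the lower stages. Their only double points are those of the individual spheres $s_x$. Each double point loop is therefore freely homotopic to a loop in some $s_x$, and hence is null-homotopic in $M$. So the discs of stage $k$ are $\pi_1$-null. Since the $s_x$ are framed, the numbers $E\cdot E$ are still even.

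\smallskip
\noindent\emph{Step 4: framings.}
Adding a local kink of sign $\varepsilon$ to $E$ does not change $E\cdot E$. Removing this kink as in Step~3, with a new sphere disjoint from the current system apart from its one dual point, changes $E\cdot E$ by $-2\varepsilon$. It also preserves the conclusions of Step~3. Repeating this, we reach $E\cdot E=0$ for every disc of stage~$k$. Thin regular neighborhoods of the discs now form the required Casson towers of height $k$.
\end{proof}

\begin{remark}\label{rem:limit}
The dual spheres of $\Sigma$ enter only in Lemma~\ref{lem:negligible}, where they ensure that loops which contract in $M$ also contract in $M\setminus\Sigma$. If $M$ is just a Casson tower of height three, the meridian of $\Sigma$ has infinite order. The double point loops of the spheres in Lemma~\ref{lem:duals} may then be nonzero powers of this meridian, and Step~1 cannot be repeated. So our argument does not apply to such a tower on its own.
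\end{remark}

\section{Explicit example: A Hopf link summed with Whitehead doubles}\label{sec:example}
Let $V$ be the boundary connected sum of $k\geq2$ copies of $S^1\times B^3$, so that $\pi_1(V)$ is free of rank $k$. Let $L=L_1\cup\dots\cup L_r$ be any link in $\partial V$ whose components are null-homotopic, and let $H$ be a Hopf link in a small ball disjoint from $L$. Replace each $L_l$ by a Whitehead double, and join this double by one arbitrary band to a component of $H$. Let $M$ be obtained from $V$ by attaching $2$-handles along the resulting two-component link, with the Seifert framings.

The Whitehead double of $L_l$ bounds an immersed disc near $L_l$ with a single double point, whose loop is homotopic to $L_l$. The components of $H$ bound embedded discs that meet once. These discs, the bands and the cores of the $2$-handles form two immersed spheres $f$ and $g$. For suitable orientations,
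\[f\cdot f=g\cdot g=0\quad\text{and}\quad f\cdot g=1.\]
The fundamental group of $f\cup g$ is generated by the $r$ double point loops, so $f\cup g$ is $\pi_1$-null. No restriction has been placed on the way null-homotopies of the $L_l$ meet each other or the two spheres.

By Theorem~\ref{thm:pairs}, $M$ is homeomorphic to $M'\#(S^2\times S^2)$, with the summand carrying $f$ and $g$. Since $M\simeq V\vee S^2\vee S^2$, with $f$ and $g$ a basis of $\pi_2(M)$, the universal cover of $M'$ is acyclic. Hence $M'$ is homotopy equivalent to $V$.

\begin{thebibliography}{CKP20}

\bibitem[Cas86]{Casson}
A.~J. Casson, \emph{Three lectures on new infinite constructions in $4$-dimensional manifolds}, \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986, 201--244.

\bibitem[CKP20]{CKP}
J.~C. Cha, M.~H. Kim, and M.~Powell, \emph{A family of freely slice good boundary links}, Math. Ann. 376 (2020), 1009--1030.

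\bibitem[CP16]{CP}
J.~C. Cha and M.~Powell, \emph{Casson towers and slice links}, Invent. Math. 205 (2016), 413--457.

\bibitem[Fre82]{Freedman}
M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem[FQ90]{FQ}
M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton Mathematical Series 39, Princeton University Press, 1990.

\bibitem[FT95a]{FT1}
M.~H. Freedman and P.~Teichner, \emph{$4$-manifold topology I: Subexponential groups}, Invent. Math. 122 (1995), 509--529.

\bibitem[FT95b]{FT2}
M.~H. Freedman and P.~Teichner, \emph{$4$-manifold topology II: Dwyer's filtration and surgery kernels}, Invent. Math. 122 (1995), 531--557.

\bibitem[GS84]{GS}
R.~E. Gompf and S.~Singh, \emph{On Freedman's reimbedding theorems}, Four-manifold theory, Contemp. Math. 35, Amer. Math. Soc., 1984, 277--309.

\bibitem[KQ00]{KQ}
V.~S. Krushkal and F.~Quinn, \emph{Subexponential groups in $4$-manifold topology}, Geom. Topol. 4 (2000), 407--430.

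\bibitem[Mil54]{Milnor}
J.~Milnor, \emph{Link groups}, Ann. of Math. (2) 59 (1954), 177--195.

\bibitem[Ope26]{OpenAI}
OpenAI, \emph{A boundary-only obstruction to four-dimensional disk embedding}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ray15]{Ray}
A.~Ray, \emph{Casson towers and filtrations of the smooth knot concordance group}, Algebr. Geom. Topol. 15 (2015), 1119--1159.

\end{thebibliography}
\end{document}
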